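\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide,tikz}
\numberwithin{equation}{section}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[teo]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Sn}{\mathbb S}
\newcommand{\St}{\widetilde{\mathbb S}}
\newcommand{\ft}{\mathfrak t}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Motion by curvature of networks with any number of triple junctions, and the failure of multiplicity one}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We describe the first singularity of the curvature flow of an embedded planar network with any number of triple junctions, assuming nothing about its blow--up limits. The multiplicity--one conjecture and the Type~I conjecture turn out to be true for at most five triple junctions and false for six.
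\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns the motion by curvature of a connected, embedded network in a strictly convex planar domain. The network is \emph{regular}: its curves meet only at triple junctions, with angles of $120$ degrees, and their remaining ends are fixed on the boundary.

The flow exists until the curvature blows up or the length of some curve degenerates~\cite{MNT,MNPS,GMP}. What happens at that time was determined for one triple junction in~\cite{MNT,MMN,P}. For two junctions, Mantegazza, Novaga and Pluda~\cite{MNP} showed that either a curve collapses with bounded curvature, or a loop shrinks to a point. Their key step is to prove, in that case, the \emph{multiplicity--one conjecture}: limits of rescalings of the flow are embedded and have multiplicity one.

With more junctions the conjecture was known for trees whose junctions stay away from each other and from the end--points. The later descriptions of the singularities, for trees in~\cite{MNP2} and for general networks in~\cite{MNPS}, assume it. A companion conjecture in~\cite{MNPS} asserts that every singularity is of \emph{Type~I}, that is, $\max|k|\le C/\sqrt{T-t}$.

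We first extend the main theorem of~\cite{MNP} to all networks, unconditionally. The area of a bounded region with $m$ corners satisfies $A'=(m-6)\pi/3$. Let $T_*$ be the least of the numbers $3A(0)/((6-m)\pi)$ over the bounded regions with $m\le5$, and $T_*=+\infty$ if there are none.

\begin{teo}\label{main}
Let $\Omega\subset\R^2$ be smooth, bounded, open and strictly convex. Let $\Sn_t$ be the curvature flow of a regular network in $\Omega$ with $N\ge1$ triple junctions, in its maximal time interval $[0,T)$. Then $T\le T_*$. As $t\to T$ the curves, parametrized with constant speed, converge uniformly, their lengths converge, and one of the following holds.
\begin{enumerate}
\item $T<T_*$. The curvature stays bounded and the curves converge in $C^1$ to an embedded limit. At least one curve collapses, and no two collapsing curves are adjacent. Each of them either joins two junctions, which merge in a $4$--point with angles of $120/60$ degrees, or joins a junction to an end--point, where two curves are left forming an angle of $120$ degrees.
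\item $T=T_*<+\infty$. Every region whose area vanishes shrinks to a point of $\Omega$, the lengths of its sides go to zero, and $\int_{\Sn_t}k^2\,ds\to+\infty$. Away from these finitely many points, the curvature is locally bounded and any collapsing curve is as in case~1.
\item $T=+\infty$. The whole flow converges exponentially fast in $W^{2,2}$, hence in $C^{1,1/2}$, to a possibly degenerate regular network with zero curvature.
\end{enumerate}
\end{teo}

The next two theorems determine how far the two conjectures are true.

\begin{teo}\label{mult}
In the same setting, let $T<+\infty$.
\begin{enumerate}
\item Every blow--up limit has multiplicity one, except possibly on half--lines of multiplicity two which do not contain the origin. These can appear only at a point to which at least two regions shrink.
\item Suppose that $N\le5$, or that no two regions shrink to the same point. Then, for $t$ close to $T$,
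\begin{equation}\label{chord}
\max_{\Sn_t}|k|\le \frac{C}{\sqrt{T-t}}\qquad\text{and}\qquad d_t(p,q)\le C|p-q|\quad\text{for all }p,q\in\Sn_t,
\end{equation}
where $d_t$ is the intrinsic distance of $\Sn_t$. In particular, every $C^1_{\rm loc}$ limit of rescalings of the networks, with arbitrary centers and factors, is embedded and has multiplicity one.
\end{enumerate}
\end{teo}

The second point covers all trees, and all networks for which the numbers defining $T_*$ are distinct.

\begin{teo}\label{counter}
There is a smooth regular network with six triple junctions and no end--points which shrinks to the origin at a finite time $T$, in such a way that:
\begin{enumerate}
\item the rescaled networks converge to the union of the standard lens and the segment joining its two junctions, and both half--lines have multiplicity two;
\item $\limsup_{t\to T}\,(T-t)^{301/601}\max_{\Sn_t}|k|>0$, so the singularity is not of Type~I.
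\end{enumerate}
\end{teo}

Here is the heuristic behind the threshold. If two sheets approach a half--line $\{y\ge s_0\}$ in the rescaled flow, their distance formally solves $w_\ft=w_{yy}-yw_y+w$, with $w_y=s_0w$ at $y=s_0$. Positive solutions grow if $s_0<1$ and can decay if $s_0>1$. Five junctions force $s_0<1$, whereas the junctions of the lens lie outside the unit circle.

Excluding multiplicity through the growth of the distance between sheets is in the spirit of Bamler and Kleiner's work on surfaces~\cite{BK}. Degenerate shrinkers with two regions and multiple curves were found by Chang and Lue~\cite{CL}. The point of Theorem~\ref{counter} is that such a shrinker arises from an embedded flow. For $T=+\infty$, convergence of the whole flow was proved by Pluda and Pozzetta~\cite{PP} when a subsequential limit is nondegenerate. We do not address the continuation of the flow after time $T$.

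Section~\ref{sec2} fixes the notation, and Section~\ref{sec3} contains curvature estimates which do not depend on the lengths of the curves. Section~\ref{sec4} studies the multiplicity of blow--up limits. Theorems~\ref{main} and~\ref{mult} are proved in Section~\ref{sec5}, and Theorem~\ref{counter} in Section~\ref{sec6}.

\section{Regular networks and their curvature flow}\label{sec2}

We write $s$ for the arclength, $\tau$ for the unit tangent, $\nu$ for its counterclockwise rotation by $\pi/2$, and $\underline k=k\nu$ for the curvature vector. The curves move by $\gamma_t=k\nu+\lambda\tau$, keeping the angle condition and the end--points $P^r\in\partial\Omega$, if there are any. A \emph{loop} is a simple closed curve in the network, and a \emph{region} is a component of its complement.

We use the following facts from~\cite{MNPS,GMP}; see also~\cite[Section~2]{MNP2}. A regular $C^2$ network has a maximal flow, unique up to reparametrization, continuous in $C^1$ and smooth for $t>0$. It stays embedded and contained in $\overline\Omega$. If $T<+\infty$, then either $\limsup\int k^2\,ds=+\infty$, or the inferior limit of the length of some curve is zero. Until Section~\ref{sec6} we may assume the flow smooth up to $t=0$.

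Along the curves,
\[
\partial_t\,ds=(\lambda_s-k^2)\,ds,\qquad \partial_tk=k_{ss}+\lambda k_s+k^3,\qquad \partial_tk_s=k_{sss}+\lambda k_{ss}+4k^2k_s .
\]
At the end--points $k=\lambda=k_{ss}=0$. At a junction, with the curves oriented outwards and suitably ordered,
\begin{equation}\label{junction}
\sum_ik_i=0,\qquad \lambda_i=\frac{k_{i+1}-k_{i-1}}{\sqrt3},\qquad (k_s+\lambda k)_i\ \text{ does not depend on } i.
\end{equation}
In particular, the speed of a junction is at most $2\max|k_i|$. The total length $L$ satisfies $L'=-\int k^2\,ds$. For a bounded region $D$ with $m$ corners, the Gauss--Bonnet theorem gives
\begin{equation}\label{area}
A'=-\int_{\partial D}k\,ds=(m-6)\frac\pi3 ,
\end{equation}
hence $T\le T_*$.

To study the flow near an end--point $P$ we add to $\Sn_t$ its reflection through $P$, as in~\cite{MNP}. By strict convexity, the \emph{doubled flow} is again a smooth flow of embedded regular networks, and $P$ is an interior point of one of its curves. None of its loops surrounds $P$.

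\section{Preliminary results}\label{sec3}

\subsection{Integral estimates}

We write $\|\cdot\|$ for the norm of $L^2(ds)$. Constants may depend on $N$, but never on the lengths of the single curves. The first two lemmas extend to networks with loops some estimates proved for trees in~\cite{MNP2}.

\begin{lemma}\label{path}
Let $f$ be $C^1$ on each curve, change sign with the orientation, and satisfy $\sum_if_i=0$ at every junction. Let $\eta\ge0$ be a $C^1$ function on $\R^2$, with $\eta f=0$ at the end--points. Then
\[
\max\eta f^2\le4^N\Big(\int|(\eta f^2)_s|\,ds+\max_\ell\min_\ell\eta f^2\Big),
\]
where $\ell$ ranges over the oriented loops along which $\eta>0$ and $f>0$. The last term is omitted if there are none.
\end{lemma}

\begin{proof}
Start from a maximum point and move in the direction for which $f>0$. On reaching a junction, continue along a curve on which $f$ is at least half of the incoming value. Stop when $\eta f^2$ vanishes or the path meets itself. In the latter case the path contains one of the loops $\ell$. At most $N$ junctions are crossed, so the estimate follows by integration along the path.
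\end{proof}

\begin{lemma}\label{energy}
Let $0\le\eta\le1$, $|\nabla\eta|\le G$ and $K=\int_{\Sn_t\cap\{\eta>0\}}k^2\,ds$. Then
\begin{gather}
\max\eta k^2\le C\big(K^{1/2}\|\eta k_s\|+GK+K^2\big),\label{sup}\\
\frac d{dt}\|\eta k\|^2+\|\eta k_s\|^2\le C\big(G^2K+K^3\big).\label{ode}
\end{gather}
\end{lemma}

\begin{proof}
On a loop $\ell$, the integral $\int_\ell k\,ds$ is an integer multiple of $\pi/3$. If $k>0$ on $\ell$ it is at least $\pi/3$, so $\min_\ell k\le\int_\ell k^2/\int_\ell k\le K$. Lemma~\ref{path} now gives~\eqref{sup}.

Let $M=\max\eta k^2$. Integrating by parts and using~\eqref{junction},
\begin{align*}
\frac d{dt}\|\eta k\|^2&=\int\big(-2\eta^2k_s^2-4\eta\eta_skk_s+\eta^2k^4+2\eta\,\partial_\nu\eta\,k^3\big)\,ds+\sum\eta^2\lambda_ik_i^2\\
&\le-\tfrac32\|\eta k_s\|^2+C\big(G^2K+MK+M^{3/2}\big),
\end{align*}
where the sum runs over all junctions and all $i$. Then~\eqref{ode} follows from~\eqref{sup} and Young's inequality.
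\end{proof}

The right side of~\eqref{ode} involves a larger set than the left side. We overcome this by working in a ball whose radius decreases in proportion to the dissipated length.

\begin{lemma}\label{epsreg}
For all $R,K_0>0$ there is $\eps>0$ such that, if
\[
\int_{\Sn_{t_0}\cap B_{2R}}k^2\,ds\le K_0\qquad\text{and}\qquad\int_{t_0}^{t_1}\!\!\int_{\Sn_t\cap B_{2R}}k^2\,ds\,dt\le\eps,
\]
then $\int_{\Sn_{t_1}\cap B_R}k^2\,ds\le16K_0$.
\end{lemma}

\begin{proof}
By scaling, let $R=1$. Put $K(r,t)=\int_{\Sn_t\cap B_r}k^2\,ds$ and $\Delta(t)=\int_{t_0}^tK(2,t')\,dt'$. With $C$ as in~\eqref{ode}, set
\[
M=8K_0,\quad C_1=C(16+4M^2),\quad\sigma=\frac M{4C_1},\quad\eps=\frac\sigma8,\quad\varrho(t)=2-\frac{4\Delta(t)}\sigma\ge\frac32 .
\]
The function $Q(t)=\sup_{0<r<\varrho(t)}(\varrho(t)-r)K(r,t)$ is continuous and $Q(t_0)<M$. It is enough to show that it never reaches $M$.

Suppose that it first does so at time $t$. Fix $r<\varrho(t)$, let $d=\varrho(t)-r\le2$, and take $\eta=1$ on $B_r$, supported in $B_{r+d/2}$, with $G=4/d$. Since $\varrho$ is nonincreasing, $K(r+d/2,t')\le2M/d$ for $t'\le t$. Hence~\eqref{ode} gives
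\[
K(r,t)\le K(r+d/2,t')+C_1d^{-2}\big(\Delta(t)-\Delta(t')\big).
\]
If $\Delta(t)\le\sigma d$, take $t'=t_0$. Otherwise take $t'$ with $\Delta(t)-\Delta(t')=\sigma d$, so that $\varrho(t')=\varrho(t)+4d$. In both cases each term on the right is at most $M/(4d)$. Thus $Q(t)\le M/2$, a contradiction.
\end{proof}

\begin{lemma}\label{Linfty}
Suppose that $\int_{\Sn_t\cap B_2}k^2\,ds\le K_0$ and $L(t)\ge1/K_0$ for $t\in[t_0,t_1)$, where $t_1-t_0\le1$. Then $|k|\le C(K_0,\delta)$ in $B_1$ for $t\in[t_0+\delta,t_1)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{energy}, the function $X=1+\int_{B_{3/2}}k_s^2\,ds+\sup_{B_{3/2}}k^4$ satisfies $\int_{t_0}^{t_1}X\,dt\le C$. Take $\eta=1$ on $B_1$, supported in $B_{3/2}$, and let $Y=1+\|\eta k_s\|^2$. By~\eqref{sup}, $\max\eta^2k^4\le CY$.

At a junction, \eqref{junction} gives
\[
\partial_t\sum_i\lambda k^2=3\sum_i\lambda k\,\partial_tk,\qquad\sum_ik_sk_{ss}=-\sum_i\big(\lambda k\,\partial_tk+\lambda k_s^2+k^3k_s\big).
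\]
Following~\cite{MNT}, we therefore consider $H=\|\eta k_s\|^2-\frac23\sum\eta^2\lambda k^2$. We have $|H-\|\eta k_s\|^2|\le CY^{3/4}$, and
\begin{align*}
H'={}&\int\big(-2\eta^2k_{ss}^2-4\eta\eta_sk_sk_{ss}+7\eta^2k^2k_s^2+2\eta\,\partial_\nu\eta\,kk_s^2\big)\,ds\\
&+\sum\big(\eta^2(\lambda k_s^2+2k^3k_s)-\tfrac23\lambda k^2\partial_t\eta^2\big)\\
\le{}&-\|\eta k_{ss}\|^2+CXY+CX^{1/4}\max\eta^2k_s^2 .
\end{align*}
Across a junction, $\eta^2k_s^2$ jumps by at most $\frac1{2N}\max\eta^2k_s^2+CY$, again by~\eqref{junction}. Its minimum is at most $K_0Y$. Joining a minimum point to a maximum point by a simple path, we find
\[
\max\eta^2k_s^2\le C\big(Y^{1/2}\|\eta k_{ss}\|+Y^{1/2}X^{1/2}+Y\big).
\]
Thus $H'\le CXY$, and $Y$ is comparable to $H+C$ for a suitable $C$. At some time in $[t_0,t_0+\delta]$ we have $Y\le C/\delta$. From then on Gronwall's lemma bounds $Y$, hence $\max\eta k^2$.
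\end{proof}

\subsection{Convergence of the curves}

The next argument is modelled on an estimate for the Navier--Stokes equations~\cite{FGT}.

\begin{prop}\label{conv}
If $T<+\infty$, then $\int_0^T\max|k|\,dt<+\infty$. The lengths of the curves converge as $t\to T$, and their constant speed parametrizations converge uniformly.
\end{prop}

\begin{proof}
Use Lemma~\ref{energy} with $\eta\equiv1$. The function $Y=1+\|k\|^2$ is integrable, because $L'=-\|k\|^2$. By~\eqref{ode}, $\|k_s\|^2/Y^2\le CY+(1/Y)'$, so this quotient is integrable too. By~\eqref{sup},
\[
\max|k|\le C\big(Y^{1/4}\|k_s\|^{1/2}+Y\big)\le C\big(Y+\|k_s\|^2/Y^2\big).
\]
The length of a curve satisfies $(L^i)'=\lambda(1)-\lambda(0)-\int_{\gamma^i}k^2\,ds$, and at constant speed $\lambda_s=k^2+(L^i)'/L^i$. Therefore
\begin{equation}\label{speed}
|(L^i)'|+|\gamma^i_t|\le C\big(\max|k|+\|k\|^2\big),
\end{equation}
and the right side is integrable.
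\end{proof}

\subsection{The monotonicity formula and the rescaled flow}

From now on $T<+\infty$, unless otherwise stated. For $\rho=(4\pi(t_0-t))^{-1/2}e^{-|x-x_0|^2/4(t_0-t)}$, Huisken's formula~\cite{H,MNT} reads
\[
\frac d{dt}\int_{\Sn_t}\rho\,ds=-\int_{\Sn_t}\Big|\underline k+\frac{(x-x_0)^\perp}{2(t_0-t)}\Big|^2\rho\,ds+\sum_r\frac{\langle P^r-x_0,\tau(P^r)\rangle}{2(t_0-t)}\,\rho(P^r,t).
\]
The absolute value of each boundary term has time integral at most $1/2$. Hence
\begin{equation}\label{length}
\mathcal H^1(\Sn_t\cap B_r(x))\le Cr\qquad\text{for all }x,\ r\text{ and }t .
\end{equation}

Fix $x_0$. If it is an end--point, replace the flow by the doubled one. Set
\[
\mu=\sqrt{2(T-t)},\qquad\ft=-\tfrac12\log(T-t),\qquad\St_\ft=\frac{\Sn_t-x_0}\mu,\qquad\Sn^r_t=\frac{\Sn_{T+r^2t}-x_0}r\quad(t<0).
\]
The normal velocity of $\St_\ft$ is $V=k+\langle x,\nu\rangle$, and the monotonicity formula gives
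\begin{equation}\label{dissip}
\int^{+\infty}\!\!\int_{\St_\ft}V^2e^{-|x|^2/2}\,ds\,d\ft<+\infty .
\end{equation}
By~\eqref{area}, the rescaled area of a bounded region either tends to infinity, or is constantly $(6-m)\pi/6$ with $m\le5$. Hence, for large $\ft$,
\begin{equation}\label{fat}
\text{every bounded region of $\St_\ft$ has area at least $\pi/6$.}
\end{equation}
In particular all loops, and the network itself, have length at least $1$.

\begin{lemma}\label{bounds}
For every $R$, the curvature of $\St_\ft$ in $B_R$ stays bounded as $\ft\to+\infty$, and $\int_\ft^{\ft+1}\sup_{B_R}|V|\to0$.
\end{lemma}

\begin{proof}
By~\eqref{length} and~\eqref{dissip}, for $t\in[-1,-1/2]$ we have $\int_{\Sn^r_t\cap B_{2R}}k^2\,ds\le C_R+g_r(t)$, where $g_r\ge0$ and $\int g_r\,dt\to0$ as $r\to0$. Take $\eps$ from Lemma~\ref{epsreg} with $K_0=C_R+1$, and fix $\delta<1/2$ with $C_R\delta<\eps$. For small $r$, that lemma applies with $t_1=-1/2$ and some $t_0\in[t_1-\delta,t_1]$. Thus $\int_{\St_\ft\cap B_R}k^2\,ds$ is bounded for large $\ft$. As $R$ is arbitrary, Lemma~\ref{Linfty} gives the first claim.

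By~\eqref{ode}, $\int_\ft^{\ft+1}\!\int_{B_{2R}}V_s^2$ is bounded. The function $V$ sums to zero at the junctions, and loops have length at least $1$. So Lemma~\ref{path} gives $\sup_{B_R}V^2\le C(\|V\|\|V_s\|+\|V\|^2)$, with norms taken in $B_{2R}$. We conclude by~\eqref{dissip}.
\end{proof}

\section{Multiplicity of the blow--up limits}\label{sec4}

\subsection{Limits of the rescaling procedure}

By Lemma~\ref{bounds} and~\eqref{length}, every sequence $\ft_j\to+\infty$ has a subsequence along which the curves of $\St_{\ft_j}$ converge in $C^1_{\rm loc}$, and each junction converges or goes to infinity. We call the limit $\Sigma$ a \emph{blow--up limit}.

For every fixed $\Lambda$, the curves and junctions in a fixed ball move by $o(1)$ during $[\ft_j-\Lambda,\ft_j+\Lambda]$, again by Lemma~\ref{bounds}. So the convergence to $\Sigma$ is uniform on these time intervals. Away from the junctions it is smooth, by interior estimates~\cite{EH}. The limit arcs solve $\underline k+x^\perp=0$. The limit is empty only if the flow stays away from $x_0$ as $t\to T$ (see~\cite[Section~5.1]{MNP}), and we disregard such points.

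The converging junctions, together with the curves between them whose length goes to zero, form connected sets called \emph{cores}. A single junction may be a core. By~\eqref{fat}, cores are trees. Their limits are the \emph{vertices} of $\Sigma$, and the maximal arcs with no vertex in their interior are its \emph{edges}. The arcs of $\St_{\ft_j}$ converging to an edge are its \emph{sheets}, and their number is its \emph{multiplicity}. A \emph{strip} is the domain between two consecutive sheets. An edge is \emph{radial} if it lies on a line through the origin, and $\Sigma$ is \emph{flat} if all its edges are radial.

\begin{prop}\label{structure}
Let $\Sigma$ be a blow--up limit.
\begin{enumerate}
\item[(a)] $\Sigma$ is a connected embedded graph, and each vertex is the limit of exactly one core. Edges of multiplicity greater than one are radial and unbounded.
\item[(b)] A vertex at which no multiple edge ends is either a triple junction, or a $4$--point with angles of $120/60$ degrees whose core has one curve.
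\item[(c)] If $\Sigma$ is flat, it is a line through the origin or a union of half--lines from the origin. Otherwise, every non--radial edge lies on a loop which meets each half--line from the origin exactly once.
\item[(d)] If $\Sigma$ is not flat, a multiple edge is a half--line $\{ye:y\ge s_0\}$ with $|e|=1$ and $s_0>0$, and its multiplicity is two. The core at its \emph{tip} $s_0e$ has exactly three junctions, and at least two regions shrink to $x_0$.
\end{enumerate}
\end{prop}

\begin{proof}
A core converging to $z$, with the curves leaving it, cuts a small ball around $z$ into sectors. By Gauss--Bonnet, a sector with $m$ corners has limit opening $\pi-m\pi/3$. So $1\le m\le3$, and $m=3$ exactly when the sector is the end of a strip. A core with two adjacent curves has a sector with $m=3$, which gives (b).

No other part of the network can pass through $z$ in the limit. Indeed, it would lie in a sector of opening at most $2\pi/3$, while its unit tangents leaving $z$ sum to zero. At a point which is not a vertex, the limit arcs cannot cross. They are therefore tangent, and coincide by uniqueness for the equation $\underline k+x^\perp=0$. Thus $\Sigma$ is an embedded graph with well defined multiplicities. No edge is a closed curve without vertices, since the network is connected and $N\ge1$. A strip along a compact edge would be closed at both ends by cores, contradicting~\eqref{fat}.

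The quantity $I=e^{-|x|^2/2}\,x\wedge\tau$ is constant along each edge, and vanishes exactly on the radial ones. If $I\neq0$ the edge stays in a bounded set, so it is compact by~\eqref{length}. Orient such edges counterclockwise around the origin. Since the unit tangents at a vertex sum to zero, the incoming and outgoing values of $I$ have the same sum. Hence every non--radial edge lies on a simple oriented cycle, along which the polar angle strictly increases. A vertex other than the origin always has a non--radial edge, because its sectors have opening at most $2\pi/3$. This proves (c).

If $\Sigma$ had two components, both would contain such a loop, since a flat component meets every loop around the origin. One of them would then be compact, hence the limit of the whole network. This is impossible, and (a) is proved.

For (d), the loops in (c) show that an unbounded edge is a half--line with $s_0>0$. Let $v_1,v_2,v_3$ be the consecutive corners of a strip along it. Let $\alpha^+,\beta,\alpha^-$ be the curves at $v_1,v_2,v_3$ which do not bound the strip. They leave these junctions at angles $120$, $180$ and $240$ degrees from $e$. If one of them belonged to the core, a neighboring sector would have three corners. It would be a strip leaving the tip in one of these three directions, whereas multiple edges leave their tips radially outwards. So the core has no other junction and the multiplicity is two.

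The loop $J$ containing the limit of $\alpha^+$ also contains that of $\alpha^-$. It is the limit of loops $J_j\subset\St_{\ft_j}$ through $v_1,v_2,v_3$. The strip lies outside $J_j$, so $\beta$ and the regions $D^\pm$ on its two sides lie inside. These regions have bounded rescaled area, hence at most five corners, and they shrink to $x_0$ by Proposition~\ref{conv}. If $D^+=D^-$, this region would have corners at $v_1$ and $v_3$, and two corners at each end of $\beta$, six in all. So $D^+\ne D^-$.
\end{proof}

If $x_0$ is an end--point, no loop of the doubled flow surrounds it. All its blow--up limits are therefore flat.

\subsection{Growth of the strips}

A strip of $\St_{\ft_j}$ can be followed during $[\ft_j-\Lambda,\ft_j]$. We denote it by $W_j(\ft)$.

\begin{lemma}\label{growth}
Suppose that the strips $W_j$ lie along a line, or along a half--line $\{ye:y\ge s_0\}$ with $0\le s_0<1$. Then there is $\Lambda>0$ such that, for large $j$,
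\[
|W_j(\ft_j)\cap B_2|\ge4\,|W_j(\ft_j-\Lambda)\cap B_2| .
\]
\end{lemma}

\begin{proof}
Away from the tip, the two sheets are graphs $u^-<u^+$ in the variable $y=\langle x,e\rangle$. They solve $u_\ft=(\arctan u_y)_y-yu_y+u$. Write $\arctan u^+_y-\arctan u^-_y=a\,(u^+_y-u^-_y)$, where $a\to1$ in $C^1_{\rm loc}$ as $j\to\infty$.

For a line, let $F=u^+-u^-$, $n=1$ and $b=a_y$. For a half--line, let $F(y,\ft)$ be the area of $W_j(\ft)\cap\{\langle x,e\rangle<y\}$, $n=2$ and $b=0$. In this case the three corners contribute exactly $\pi$ to the turning of the boundary. So, before rescaling, the area to the left of a fixed cross--section has derivative $\arctan u_y^+-\arctan u_y^-$. In both cases $F>0$ and
\begin{equation}\label{linear}
F_\ft=aF_{yy}+(b-y)F_y+nF,
\end{equation}
with $a\to1$ and $b\to0$ locally uniformly.

For $n=1$ let $f=9-y^2$, so that $f''-yf'+f\ge7$. For $n=2$ fix $\sigma\in(s_0,1)$, and let $f=y^2-\sigma^2-(1-\sigma^2)y^4/18$ for $y>0$. Then
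\[
f''-yf'+2f=(1-\sigma^2)\Big(2+\frac{y^4-6y^2}9\Big)\ge1-\sigma^2 .
\]
The closure $\mathcal I$ of $\{f>0\}$ is a compact interval away from the tip. Its interior contains $[-2,2]$ if $n=1$, and $[3/2,2]$ if $n=2$. There is $\kappa>0$, independent of $\Lambda$, such that $e^{\kappa\ft}f$ is a subsolution of~\eqref{linear} on $\mathcal I$ for large $j$.

Let $A_j=|W_j(\ft_j-\Lambda)\cap B_2|$. Then $\max_{\mathcal I}F(\cdot,\ft_j-\Lambda)\ge A_j/4$. The parabolic Harnack inequality~\cite{KS} gives $F(\cdot,\ft_j-\Lambda+1)\ge cA_jf$ on $\mathcal I$, with $c>0$ independent of $\Lambda$. By comparison, $F(\cdot,\ft_j)\ge cA_je^{\kappa(\Lambda-1)}f$. Finally, $|W_j(\ft_j)\cap B_2|$ is at least $\int_{-1}^1F\,dy$ if $n=1$, and at least $F(3/2)$ if $n=2$. It remains to take $\Lambda$ large.
\end{proof}

\begin{lemma}\label{record}
Let $0<\varrho\le1$. If some blow--up limit at $x_0$ has a multiple edge meeting the open ball $B_\varrho$, then some blow--up limit at $x_0$ has a double half--line with $s_0=\varrho$.
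\end{lemma}

\begin{proof}
Let $\omega(\ft)$ be the infimum of the areas of the components of $B_2\setminus\St_{\ft'}$ which meet $B_\varrho$, over all $\ft'\le\ft$. It is positive, because the flow is smooth and embedded on compact time intervals. By hypothesis it tends to zero. So there are times $\ft_j\to+\infty$, and such components of $B_2\setminus\St_{\ft_j}$, with area less than $2\omega(\ft_j)$.

Pass to a blow--up limit. Since their area vanishes, these components are of the form $W_j(\ft_j)\cap B_2$, for strips along an edge meeting $\overline B_\varrho$. If this edge met $B_\varrho$, so would $W_j(\ft_j-\Lambda)$. Lemma~\ref{growth} would then give $\omega(\ft_j)\le\omega(\ft_j)/2$. Hence the edge is a half--line with $s_0=\varrho$.
\end{proof}

\begin{prop}\label{flat}
Every flat blow--up limit has multiplicity one. It is a line, a standard triod, or two lines crossing at $60$ degrees.
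\end{prop}

\begin{proof}
Otherwise, by Lemma~\ref{record}, for every $n$ there is a limit $\Sigma_n$ with a double half--line and $s_0=1/n$. It is not flat. Take $v_1,v_2,v_3$ and $D^+$ as in the proof of Proposition~\ref{structure}. The region $D^+$ has rescaled area less than $\pi$, and an opening of $60$ degrees at the tip. So the component $W$ of $D^+\cap B_2$ with a corner at $v_2$ has area at least some $a_n>0$, along the sequence converging to $\Sigma_n$.

Choose a time $\ft_n\ge2n$ in that sequence, so late that the curves $v_1v_2$ and $v_2v_3$ are shorter than $1/n$, lie in $B_{2/n}$, and
\[
\int_{\ft_n-n}^{\ft_n}\!\int_{\St_\ft\cap B_2}|V|\,ds\,d\ft<\frac{a_n}2 .
\]
A subsequence of $\St_{\ft_n}$ has a limit with a core at the origin containing $v_1,v_2,v_3$. This limit has a multiple edge starting at the origin, so it is flat. Since $D^+$ has bounded area, $W$ cannot fill a sector of positive opening. Hence it is the part in $B_2$ of a strip with $s_0=0$. Its area changes by less than $a_n/2$ during $[\ft_n-n,\ft_n]$, contradicting Lemma~\ref{growth}.

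The last statement follows from Proposition~\ref{structure}(b) and~(c).
\end{proof}

\subsection{Networks with at most five triple junctions}

We use a result of Abresch and Langer~\cite{AL}; see also~\cite[Section~2]{CL}. Along a solution of $\underline k+x^\perp=0$ other than a line or the circle, $r=|x|$ is periodic and oscillates monotonically between its extrema. The polar angle swept in one period lies in $(\pi,\sqrt2\pi)$, and half of it is swept while $r$ decreases.

\begin{prop}\label{five}
If $N\le5$, every blow--up limit has multiplicity one.
\end{prop}

\begin{proof}
By Proposition~\ref{flat} we may assume that $x_0$ is not an end--point, and consider only non--flat limits. We show that every double half--line has $s_0<1$. By Lemma~\ref{record} with $\varrho=1$, there are then none at all.

Keep the notation of the proof of Proposition~\ref{structure}, and let $w$ be the other end of $\beta$. We claim that $w\in J_j$. Suppose not. Let $i\ge1$ be the number of junctions strictly inside $J_j$. Let $i'\ge1$ be the number of junctions on $J_j$ whose third curve points inwards. Counting the ends of the curves inside $J_j$ shows that $3i+i'$ is even. Neither $v_1$ nor $v_3$ is counted, so $i+i'\le3$. Hence $i=i'=1$, and $w$ carries a closed curve. But then $D^+=D^-$, which we have excluded.

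At most one junction is different from $v_1,v_2,v_3,w$. So one of the two arcs of $J_j$ from $v_1$ or $v_3$ to $w$ is a single curve, say $\alpha^+$. The limit of $\beta$ is radial and ends on $J$, necessarily on the other side of the origin. Therefore the limit of $\alpha^+$ sweeps a polar angle of exactly $\pi$.

Let $\psi$ be the angle from $x$ to $\tau$ along this arc, so that $r_s=\cos\psi$ and $re^{-r^2/2}\sin\psi$ is constant. The angle conditions give $\psi=2\pi/3$ at both ends. In one period this value is taken only at two radii $r_+\ge1\ge r_-$. They are met in this order, within the same interval of decrease of $r$. If $s_0\ge1$, the arc starts at $r_+$. Then it either lies in that interval and sweeps less than $\pi/\sqrt2$, or contains a full period and sweeps more than $\pi$. Both are impossible.
\end{proof}

\section{Analysis of singularities}\label{sec5}

\subsection{Regularity when the multiplicity is one}

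White's theorem~\cite{W} provides $\eps_0>0$ with the following property. If a smooth curve shortening flow has Gaussian density ratios at most $1+\eps_0$ in a parabolic cylinder of radius $r$, then $|k|\le C/r$ in the half cylinder. We may assume $\eps_0<1/2$. The next two statements adapt arguments of~\cite{MMN,MNP}.

\begin{lemma}\label{annulus}
Let $r_j\to0$ and let $\Sn^{r_j}_{-1/2}$ converge to a limit $\Sigma$ of multiplicity one. There are $\sigma_0,C>0$ such that the following holds for large $j$ and $t\in[-\sigma_0,0)$. In $\{1/2\le|x|\le4\}$, the network $\Sn^{r_j}_t$ consists of disjoint, almost radial arcs, one for each end of $\Sigma$, with $|k|\le C$.
\end{lemma}

\begin{proof}
For each $t<0$ we have $\Sn^{r_j}_t\to\sqrt{-2t}\,\Sigma$. Outside a compact set, $\Sigma$ is a union of distinct radial half--lines. Fix $\sigma$ small, and use the monotonicity formula starting from time $-2\sigma$. By~\eqref{length} and the convergence, the density ratios with center in $\{1/4\le|x|\le5\}\times[-\sigma,0)$ and scale at most $\sqrt\sigma$ are below $1+\eps_0$ for large $j$. So this set contains no junction, where the density is $3/2$, and White's theorem bounds the curvature. If $\sigma_0\ll\sigma$, the arcs move very little after time $-\sigma_0$.
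\end{proof}

\begin{prop}\label{regular}
If one blow--up limit at $x_0$ is flat, the curvature is bounded in a neighborhood of $x_0$ as $t\to T$.
\end{prop}

\begin{proof}
By Proposition~\ref{flat}, Lemma~\ref{annulus} applies. Take $\eta=1$ on $B_1$, supported in $B_2$, and let $Y=\|\eta k\|^2$ on $\Sn^{r_j}_t$. By~\eqref{ode} and the bound in the annulus, $Y'\le C(1+Y)^3$ on $[-\sigma_0,0)$, with $C$ independent of $j$. Choose $\sigma<\sigma_0$ with $8C\sigma<1/2$. Since $\Sigma$ is flat, \eqref{dissip} gives $\int_{-\sigma}^{-\sigma/2}Y\,dt\to0$. So, for a fixed large $j$, we have $Y\le1/2$ at some time in $[-\sigma,-\sigma/2]$, and $Y\le1$ from then on. Lemma~\ref{Linfty} concludes the proof.
\end{proof}

\begin{prop}\label{typeI}
If all the blow--up limits at all points have multiplicity one, then~\eqref{chord} holds.
\end{prop}

\begin{proof}
It suffices to bound the two ratios along a subsequence of any sequence $t_j\to T$, $p_j,q_j\in\Sn_{t_j}$. We may assume that $p_j$ and $q_j$ converge to the same point $x_0$. Let $r_j=\max\{|p_j-x_0|,|q_j-x_0|,\mu(t_j)\}$. After passing to a subsequence, $\Sn^{r_j}_{-1/2}\to\Sigma$, and the times $(t_j-T)/r_j^2$ converge to some $\bar t\in[-1/2,0]$.

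Suppose first that $|p_j-q_j|=o(r_j)$. If $\bar t<0$ we use Lemma~\ref{bounds} and Proposition~\ref{structure}(b). If $\bar t=0$ we use Lemma~\ref{annulus}. In both cases, in a ball of radius $cr_j$ around $p_j$, the network has curvature at most $C/r_j$, and is a tree with at most two junctions and almost straight curves. A path in such a tree turns by at most slightly more than $120$ degrees. Hence $d_{t_j}(p_j,q_j)\le3|p_j-q_j|$. The choice $q_j=p_j$ gives the curvature bound.

Otherwise, we may assume $|p_j-q_j|\ge cr_j$. We claim that $\Sn_{t_j}\cap B_{Rr_j}(x_0)$ is connected for some fixed $R\ge2$. If $\bar t<0$, this follows from the connectedness of $\Sigma$. If $\bar t=0$, it holds with $R=2$ at the rescaled time $-\sigma_0$, and persists by Lemma~\ref{annulus}. Thus $d_{t_j}(p_j,q_j)\le Cr_j$ by~\eqref{length}.
\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem~\ref{mult}]
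The first point follows from Propositions~\ref{structure}(d) and~\ref{flat}. Under either hypothesis of the second point, all blow--up limits have multiplicity one, by the first point or by Proposition~\ref{five}. So Proposition~\ref{typeI} applies. The second inequality in~\eqref{chord} is scale invariant. It prevents points at positive intrinsic distance from merging in any limit of rescalings.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $T<+\infty$. The curves and their lengths converge by Proposition~\ref{conv}. Let $\mathcal C$ be the set of points having a non--flat blow--up limit. Such a limit contains a loop around the origin. Hence each point of $\mathcal C$ lies in $\Omega$, and some region shrinks to it. In particular $\mathcal C$ is finite. By Proposition~\ref{regular}, the curvature is locally bounded outside $\mathcal C$.

Conversely, let $D$ be a region whose area vanishes at time $T$. Its boundary converges to a connected set. Suppose that this set contains a point $x_0\notin\mathcal C$. The speed is bounded near $x_0$, so $\operatorname{dist}(x_0,\partial D)\le C(T-t)=o(\mu)$. By Proposition~\ref{flat}, the rescalings of $D$ then fill an infinite sector in the limit, although their area is constant. Thus $D$ shrinks to a point of $\mathcal C$. Its perimeter goes to zero by~\eqref{length}, and~\eqref{area} gives
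\[
\int_{\partial D}k^2\,ds\ge\frac{\pi^2}{9\,\mathcal H^1(\partial D)}\to+\infty .
\]
In particular, $\mathcal C\neq\emptyset$ if and only if $T=T_*$.

Let $x_0\notin\mathcal C$. The junctions converging to $x_0$ are at distance $O(T-t)$ from it, so they form the core of every blow--up limit. By Proposition~\ref{flat}, this core has at most one curve, whose collapse produces a $4$--point with angles of $120/60$ degrees. If $x_0$ is an end--point, the same holds for the doubled flow. By symmetry the core is then empty or is the doubled boundary curve, which leaves two curves at $120$ degrees.

If $T<T_*$, the curvature is bounded, so the convergence is $C^1$. Some curve collapses by the maximality of $T$, and the limit is embedded by~\eqref{chord}. This completes cases~1 and~2.

Now let $T=+\infty$. Areas are positive and bounded, so by~\eqref{area} every bounded region has six corners and $\int_{\partial D}k\,ds=0$. Therefore $k=\theta_s$ for a function $\theta$ which is continuous on the whole network. Normalizing $\theta$ to vanish somewhere, we have $|\theta|\le L^{1/2}\|k\|$. Integration by parts produces no boundary terms, so
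\[
\|k\|^2=-\int\theta k_s\,ds\le L(0)\,\|k\|\,\|k_s\| .
\]
By~\eqref{ode}, $K=\|k\|^2$ satisfies $K'\le-K/L(0)^2+CK^3$. Since $K$ is integrable, it becomes small and then decays exponentially. By~\eqref{ode} the same holds for $\int_t^\infty\|k_s\|^2$. By~\eqref{sup} we have $\max|k|\le C(K^{1/3}+K+\|k_s\|^2)$, so $\int_t^\infty\max|k|$ decays exponentially too.

By~\eqref{speed}, the curves and their lengths converge exponentially. Since $\int_0^1|\gamma^i_{xx}|^2\,dx\le L^3K$, the convergence holds in $W^{2,2}$, and the limits are segments or points. At least one is a segment, because there are two end--points or a region of constant area. As the oscillation of $\theta$ goes to zero, the unit tangents of all the curves converge as well. So the limit is a possibly degenerate regular network.
\end{proof}

\section{Singularity formation in an explicit case}\label{sec6}

We now prove Theorem~\ref{counter}. Fix $p=601/600$ and $\delta=10^{-6}$. The parameter $\eps>0$ will be taken small, after all other constants. In this section $\mu=\sqrt{1-2t}$.

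\subsection{The network}

The network is symmetric with respect to both axes (Figure~\ref{fig}). Its part in the first quadrant consists of the segment from the origin to a junction $Q=(b,0)$, and of three curves meeting at a junction $O=(a,h)$. The curve $\gamma^1$ goes from the vertical axis to $O$, the curve $\gamma^2$ from $Q$ to $O$, and the curve $\gamma^3$ from $O$ to $Q'=(c,0)$. Both $\gamma^1$ and $\gamma^3$ meet the axes orthogonally and continue smoothly into their mirror images. There are thus six triple junctions. Let $D$ and $E$ be the domains in the quadrant below $\gamma^1$ and $\gamma^3$, separated by $\gamma^2$.

\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=1.15]
\foreach \sx in {1,-1}{\foreach \sy in {1,-1}{
\draw[xscale=\sx,yscale=\sy] (0,0)--(0.98,0)--(1.1,0.21) (1.1,0.21) to[out=120,in=0] (0,0.82) (1.1,0.21)--(3,0.21) arc (90:0:0.21);}}
\path[font=\scriptsize] (1.25,0.38) node{$O$} (0.8,-0.15) node{$Q$} (3.45,0) node{$Q'$} (0.65,0.92) node{$\gamma^1$} (2.2,0.4) node{$\gamma^3$} (0.4,0.33) node{$D$} (2.2,0.05) node{$E$};
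\begin{scope}[xshift=6.6cm]
\foreach \sx in {1,-1}{\foreach \sy in {1,-1}{
\draw[xscale=\sx,yscale=\sy] (0,0)--(1.15,0) to[out=120,in=0] (0,0.6);}}
\draw[very thick] (1.15,0)--(2.4,0) (-1.15,0)--(-2.4,0);
\path[font=\scriptsize] (1.8,0.2) node{$2$} (-1.8,0.2) node{$2$};
\end{scope}
\end{tikzpicture}
\caption{The initial network (not to scale) and its blow--up limit.}\label{fig}
\end{figure}

At time zero we take $h=h_0=\eps/20$, and $\gamma^2$ is a segment of slope $\sqrt3$. The curve $\gamma^1$ is a circular arc centered on the vertical axis, with slope $-\sqrt3$ at $O$. Its radius $r_0$ is chosen so that $|D|=\pi/6$. As $\eps\to0$,
\[
r_0^2\to\frac{4\pi}{4\pi-3\sqrt3}=1.70\ldots,\qquad a\to1.13\ldots
\]
The curve $\gamma^3$ is a horizontal segment followed by a smooth concave cap of width $h_0$. Its length is chosen so that $|E|=\pi/4$, hence $c\ge5\pi/\eps$. For $\Omega$ we take a large disk.

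By uniqueness the flow keeps the symmetries, and by embeddedness the three curves stay in the quadrant. The domains $D$ and $E$ are halves of regions with four and three corners. So~\eqref{area} gives
\[
|D|=\frac\pi6\mu^2,\qquad|E|=\frac\pi4\mu^2,\qquad T\le T_*=\frac12 .
\]

\subsection{Barriers}

We claim that, for all $t\in[0,T)$,
\begin{equation}\label{boot}
h^2\le\frac{\eps\mu^{2p}}{200},\qquad c\ge\frac{2\mu}\delta,\qquad\gamma^1\cup\gamma^2\subset\{x_1\le4\mu\}.
\end{equation}
These inequalities are strict at $t=0$. We assume them on $[0,t_1]$, with $t_1<T$, and show that they are strict there. Notice that $h\le\sqrt\eps\,\mu$.

\medskip\noindent\emph{Step 1: the tangent directions.}
Write the tangent angles of $\gamma^1,\gamma^2,\gamma^3$ as $\theta-\pi/3$, $\theta+\pi/3$ and $\theta$. (An angle function of this kind is used in~\cite{INS}.) Both $\theta$ and the coordinate $x_1$ solve $f_t=f_{ss}+\lambda f_s$, are continuous at $O$, and have outward derivatives summing to zero there. So the maximum principle applies to them on the union of the three curves. The boundary values of $\theta$ are $\pi/3$ on the vertical axis, $0$ at $Q$, and $-\pi/2$ at $Q'$. Hence $-\pi/2\le\theta\le\pi/3$.

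The function $\theta+\delta x_1/\mu$ is a supersolution. It is nonnegative initially and, by~\eqref{boot}, on the boundary. Therefore
\begin{equation}\label{theta}
\theta\ge-4\delta\qquad\text{in }\{x_1\le4\mu\}.
\end{equation}
It follows that $\gamma^1$ is the graph of a nonincreasing function $u^1\ge h$ on $[0,a]$, and that $|x_1-a|\le h$ on $\gamma^2$. By the strong maximum principle, $\theta>-\pi/2$ except at $Q'$. So $\gamma^3$ is the graph of a function $u^3$ on $[a,c]$, with $u^3_x\le\sqrt3$. Both functions solve $u_t=(\arctan u_x)_x$.

\medskip\noindent\emph{Step 2: the position of the junction.}
Let $y_0=\sqrt{9/8}$. We show that
\begin{equation}\label{position}
y_0\mu\le a+h\le3\mu .
\end{equation}
On $[0,a]$ consider $Z(x,t)=|D|-\int_0^xu^1$. It satisfies
\begin{equation}\label{Z}
Z_t=\arctan Z_{xx}-\frac\pi3,\qquad Z(0,t)=\frac\pi6\mu^2,\qquad Z_x(a,t)=-h,\qquad|Z(a,t)|\le h^2 .
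\end{equation}
The last bound holds because $Z(a,t)$ is the signed area between $\gamma^2$ and the line $x_1=a$. A function $\mu^2z(x/\mu)$ is a subsolution of this equation if
\[
\mathcal Gz:=2z-yz'+\arctan z''-\frac\pi3\ge0,
\]
and a supersolution if $\mathcal Gz\le0$.

For the lower barrier take
\[
z(y)=\int_y^{y_0}\Big(\sqrt{\tfrac32-\xi^2}-d\Big)\,d\xi,\qquad dy_0=\frac\pi{12}+\frac{3\sqrt3}{16}.
\]
Then $z(0)=\pi/6$, and differentiation gives $\mathcal Gz=dy-\frac12\arcsin(y\sqrt{2/3})$. This is concave, vanishes at $0$, and
\[
\mathcal Gz(y_0)=-y_0z'(y_0)=\frac{3\sqrt3}{16}-\frac\pi{12}>0 .
\]
So there are $y_1\in(y_0,1.1)$ and $\kappa>0$ such that $\mathcal Gz\ge0$ and $z'\le-\kappa$ on $[0,y_1]$. In particular $z(y_1)<0$.

Let $\underline Z=\mu^2z(x/\mu)$. We claim that $Z\ge\underline Z$ for $0\le x\le\min\{a,y_1\mu\}$. At $x=0$ the two functions agree. If $x=y_1\mu\le a$, then $Z\ge-h^2>\underline Z$. If $x=a\le y_1\mu$, then $(Z-\underline Z)_x\ge\kappa\mu-h>0$, so no minimum occurs there. At time zero $Z-\underline Z$ is concave, since $r_0^2>3/2$, hence nonnegative. The claim follows by the maximum principle. Now, if $a\le y_0\mu$,
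\[
h^2\ge\underline Z(a,t)\ge\kappa\mu(y_0\mu-a),
\]
which gives $y_0\mu-a\le h$. This is the first inequality in~\eqref{position}.

For the upper barrier take $\zeta=\frac\pi{96}(2-y)^2(4+y)$ on $[0,2]$, extended by zero, and $\overline Z=\mu^2\zeta(x/\mu)$. On $[0,2]$ one computes
\[
\zeta(0)=\frac\pi6,\qquad\mathcal G\zeta\le-\frac\pi{96}(6y+y^3)\le0,\qquad(\zeta')^2\le\zeta .
\]
At time zero $\overline Z-Z$ is concave, since $\zeta''=\pi y/16\le y/r_0$. It vanishes at $0$ and is positive at $a$, so it is nonnegative. Where $x\ge2\mu$ we have $(Z-\overline Z)_x<0$, so $Z-\overline Z$ has no maximum there. A positive maximum at $x=a$ would give $h^2\le\overline Z_x^2\le\overline Z<Z\le h^2$. Hence $Z\le\overline Z$. If $a>2\mu$, this yields
\[
-h^2\le Z(a,t)\le Z(2\mu,t)-h(a-2\mu)\le-h(a-2\mu).
\]
So $a\le2\mu+h$, and~\eqref{position} is proved.

\medskip\noindent\emph{Step 3: the thin region.}
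For $a+h\le x\le c$, let $U(x,t)=|E\cap\{x_1<x\}|$. Then $U_x=u^3$. Moreover $U_t$ is the integral of $k$ from $Q$ to the point of $\gamma^3$ with abscissa $x$. Since $\theta(Q)=0$, this means
\[
U_t=\arctan U_{xx}.
\]
Let $g=x^2-\frac{17}{16}\mu^2$ and $\overline U=\eps g^p$. By~\eqref{position}, $g\ge x^2/18\ge\mu^2/16$. Therefore
\[
0<\overline U_{xx}=\eps pg^{p-1}\Big(2+4(p-1)\frac{x^2}g\Big)\le2.12\,\eps pg^{p-1}<\frac{17}8\eps pg^{p-1}=\overline U_t ,
\]
so $\overline U$ is a strict supersolution.

At time zero, $U\le h_0x<\overline U$. At $x=a+h$, Step~1 and~\eqref{boot} give
\[
U\le2h\cdot(1+\sqrt3)h\le6h^2<\eps(\mu^2/16)^p\le\overline U .
\]
At $x=c$ we have $U_x=0<\overline U_x$, so a first contact cannot occur there. Hence
\begin{equation}\label{thin}
U(x,t)<\overline U(x,t)\le\eps x^{2p}.
\end{equation}

\medskip\noindent\emph{Step 4: the inequalities~\eqref{boot} are strict.}
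For the third one, this follows from~\eqref{position}. Taking $x=c$ in~\eqref{thin} gives
\begin{equation}\label{far}
c>\Big(\frac{\pi\mu^2}{4\eps}\Big)^{1/(2p)}\ge\Big(\frac\pi{4\eps}\Big)^{1/(2p)}\mu,
\end{equation}
which improves the second one for small $\eps$.

For the first one, \eqref{theta} gives $u^3_x\ge-5\delta$ on $[a,4\mu]$. So $u^3\ge h/2$ on $[a,a+h/(10\delta)]$, an interval contained in $[a,4\mu]$ for small $\eps$. Then~\eqref{thin} gives
\[
\frac{h^2}{25\delta}\le\frac h2\Big(\frac h{10\delta}-h\Big)\le U(4\mu,t)\le17\eps\mu^{2p}.
\]
Thus $h^2\le425\,\delta\eps\mu^{2p}<\eps\mu^{2p}/200$. By continuity, \eqref{boot}--\eqref{far} hold on all of $[0,T)$.

\subsection{Proof of Theorem~\ref{counter}}

Suppose that $T<1/2$. By~\eqref{position} and~\eqref{far}, only $\gamma^2$ and its mirror images can collapse. But $\gamma^2$ is adjacent to one of its mirror images, which contradicts case~1 of Theorem~\ref{main}. So $T=1/2$, and $\mu=\sqrt{2(T-t)}$. All four bounded regions vanish at this time. By case~2 of that theorem and by symmetry, the network shrinks to the origin.

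Consider any blow--up limit at the origin. We have $h/\mu\to0$ and $c/\mu\to+\infty$, and $a/\mu$ converges along the sequence to some $s_0\in[y_0,3]$. By~\eqref{thin}, for each fixed $y>s_0$,
\[
\mu^{-2}U(\mu y,t)\le\eps\mu^{2p-2}y^{2p}\to0 .
\]
Hence the rescalings of $\gamma^3$ and of its mirror image both converge to $[s_0,+\infty)\times\{0\}$. This half--line and its opposite have multiplicity two.

The central curve converges to the segment between the two tips. The upper and lower curves converge to arcs solving $\underline k+x^\perp=0$, which meet the axis at the tips at $60$ degrees. With the two half--lines, these arcs form an embedded lens--shaped regular shrinker, symmetric with respect to both axes. It is the standard lens, which is unique~\cite{CG,S}. So the limit does not depend on the sequence, and the first point is proved.

The point $Q'$ moves with speed $|k(Q')|$ and tends to the origin. By~\eqref{far},
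\[
\int_t^T\max|k|\,dt'\ge c(t)\ge(T-t)^{300/601},
\]
which implies the second point. To have initial data satisfying all the compatibility conditions, it is enough to start from $\Sn_t$ for some $t>0$.\qed

\begin{rem}
Multiplicity two also occurs with fixed end--points. Let $\gamma^3$ be initially the horizontal segment from $O$ to the end--point $(10,h_0)$. Then $\theta_s=0$ there, so $\theta\ge0$ everywhere, and the condition on $c$ in~\eqref{boot} is not needed. In Step~3, contact at the right boundary is excluded by $U_x=h_0<\overline U_x$. The rest of the argument is unchanged and gives the same blow--up limit, with only two collapsing regions. Since $u^3$ is now nondecreasing, \eqref{thin} gives $u^3(x,T)\le Cx^{2p-1}=o(x)$ as $x\to0$. The limit network thus consists of four curves forming two cusps at the origin.
\end{rem}

\end{document}
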